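\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbf{C}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\F}{\mathcal{F}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\newtheorem{defi}[thm]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title{Hyperbolic foliations with isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 32S65, 37F75, 32Q45}

\keywords{Holomorphic foliation, Poincar\'e metric, uniformization, Brody hyperbolicity}

\begin{abstract}
We consider holomorphic foliations by curves on compact complex manifolds, with isolated but otherwise arbitrary singularities. We prove that if every leaf is hyperbolic, then the foliation is Brody hyperbolic, the uniformizations of its leaves form a normal family, and its leafwise Poincar\'e metric is continuous. In this setting, this solves the continuity problem raised by Lins Neto and Canille Martins. We also prove that the hyperbolicity of all the leaves is an open condition, and we estimate the Poincar\'e metric near a singular point. Finally, we show that continuity may fail when the singular set contains a rational curve.
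\end{abstract}

\maketitle

\section{Introduction}

A holomorphic foliation by curves~$\F$ on a complex manifold~$M$, with singular set~$S$, is \emph{hyperbolic} if all the leaves of its restriction to~$M\setminus S$ are covered by the disk. Their Poincar\'e metrics may be compared with a Hermitian metric on~$M$, and the ratio is a positive function~$\eta$ on~$M\setminus S$, the \emph{modulus of uniformization}. Since each leaf is uniformized on its own, it is not clear that~$\eta$ is continuous, or even locally bounded. The problem of deciding when it is continuous goes back to Verjovsky~\cite{verjovsky}, and is the first of the two problems posed by Lins Neto and Canille Martins in~\cite{ln-cm}. Its boundedness is the \emph{Brody hyperbolicity} of Dinh, Nguy\^en and Sibony~\cite{dns}, a standing hypothesis in much of the ergodic theory of singular foliations. In this article we settle both matters for foliations with isolated singularities on compact manifolds.

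When there are no singularities, continuity is due to Verjovsky~\cite{verjovsky} and Candel~\cite{candel}. The results that allow singular points rely on additional hypotheses, of two kinds. Those of the first kind restrict the singularities. Candel and G\'omez-Mont~\cite{candel-gm} and Lins Neto~\cite{ln94, ln00} deal with non-degenerate ones (see also~\cite{glutsyuk, bacher}). Lins Neto and Canille Martins~\cite{ln-cm} deduce continuity from the existence of a complete ultra-hyperbolic metric, which they construct near saddle-nodes and near singular points whose first non-zero jet has an isolated zero. Brunella~\cite{brunella-inv} treats nef foliations with reduced singularities on K\"ahler surfaces.

The hypothesis of the second kind is that of Forn\ae ss and Sibony~\cite{fs}, who exclude all the entire curves tangent to~$\F$, \emph{including those that pass through~$S$}. This is much stronger than hyperbolicity. It forbids, for instance, every invariant rational or elliptic curve, however many singular points it may carry.

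We show that no additional hypothesis is needed. Our main result, Theorem~\ref{thm:main}, implies that \emph{on a compact complex manifold, every hyperbolic foliation with isolated singularities is Brody hyperbolic, and its modulus of uniformization extends to a continuous function on~$M$ that vanishes exactly on~$S$} (Corollary~\ref{cor:equiv}). Moreover, every sequence of uniformizations of leaves has a subsequence converging either to the uniformization of a leaf or to a singular point. The manifold need not be K\"ahler, and nothing is assumed about the canonical bundle of the foliation. Boundedness and continuity on~$M\setminus S$ hold, more generally, whenever~$S$ contains no entire curve.

The theorem is proved for families, and it follows that, among foliations with isolated singularities, \emph{hyperbolicity is an open condition} (Corollary~\ref{cor:open}). In other words, a limit of foliations having a non-hyperbolic leaf has a non-hyperbolic leaf as well, provided that its singularities remain isolated. It also follows that a closed geodesic of bounded length can only disappear by collapsing onto a singular point (Corollary~\ref{cor:cycles}).

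All of this rests on a local statement, Proposition~\ref{prop:limit}: a limit of \emph{immersed} disks contained in leaves cannot cross the singular set. An entire curve tangent to~$\F$ may well go through a singular point, but one that arises from Brody's reparametrization of uniformizations cannot. The proof is short. It uses the time form of a local vector field, a classical tool (see, for instance, \cite{rebelo}), and no information on the singularity. A quantitative version of the argument gives, near an isolated zero of a vector field~$Z$ generating~$\F$,
\[ \eta\leq C_\epsilon\,|Z|^{\frac{1}{\theta}-\epsilon}\quad\text{for every }\epsilon>0,\]
where~$\theta$ is a \L ojasiewicz exponent of~$Z$ (Theorem~\ref{thm:decay}). The exponent~$1/\theta$ cannot be improved in general.

Some hypothesis on the singular set is necessary. In Example~\ref{ex:flop} we give a hyperbolic foliation on a projective threefold, singular along one smooth rational curve and at finitely many other points, whose Poincar\'e metric is discontinuous.

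We do not address foliations having both hyperbolic and parabolic leaves. For these, on compact K\"ahler manifolds and with a suitable definition of leaf, Brunella proved that the Poincar\'e metric varies plurisubharmonically~\cite{brunella-cime}. Our arguments do not decide whether it is continuous in that generality.

Basic facts about foliations by curves and the uniformization of their leaves may be found in~\cite{brunella-cime} and~\cite{fs}.

\section{Definitions and the problem of continuity}

We fix the terminology and recall the half of the continuity statement that holds for every foliation.

\subsection{The modulus of uniformization}

Let~$M$ be a complex manifold endowed with a Hermitian metric. A \emph{foliation by curves}~$\F$ on~$M$ is given by a holomorphic line bundle~$T_\F$ and a holomorphic bundle map~$T_\F\to TM$ that does not vanish identically. Locally, this map is a vector field~$Z$, well defined up to multiplication by a non-vanishing function. Its zero set is the \emph{singular set}~$S$. (The customary requirement that~$S$ have codimension at least two will play no role in the proofs.) The \emph{leaves} of~$\F$ are those of the regular foliation induced on~$M\setminus S$. A holomorphic map from a connected Riemann surface to~$M\setminus S$ that is tangent to~$\F$ is a holomorphic map into a leaf. An \emph{entire curve} is a non-constant holomorphic map defined on~$\C$. We denote by~$\D_r$ the disk~$\{|z|<r\}$, and set~$\D=\D_1$.

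\begin{defi}
The \emph{modulus of uniformization} of~$\F$ at a point~$p\in M\setminus S$ lying on the leaf~$L$ is
\[\eta(p)=\sup\{\|f'(0)\| \;:\; f:\D\to L \text{ holomorphic},\ f(0)=p\}\in(0,+\infty].\]
The foliation is \emph{hyperbolic} if~$\eta$ is everywhere finite, and \emph{Brody hyperbolic} if~$\eta$ is bounded.
\end{defi}

If the leaf~$L$ is hyperbolic, a \emph{uniformization} of~$L$ is a holomorphic covering map~$f:\D\to L$. By Schwarz's lemma, it satisfies
\begin{equation}\label{eq:unif}
\eta(f(z))=(1-|z|^2)\,\|f'(z)\|.
\end{equation}
Conversely, a holomorphic map~$f:\D\to L$ such that~$\|f'(0)\|=\eta(f(0))$ is a uniformization. Up to a constant factor, the Poincar\'e length of a vector~$v$ tangent to~$L$ at~$p$ is~$\|v\|/\eta(p)$, so the continuity of the leafwise Poincar\'e metric is equivalent to that of~$\eta$.

If~$L$ is not hyperbolic, there is a holomorphic immersion~$\C\to L$ through each of its points, and~$\eta$ is infinite along~$L$. In both cases, \emph{the supremum defining~$\eta$ may be taken over immersions}.

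\subsection{Lower semicontinuity}

The following fact is well known~\cite{verjovsky, ln-cm}. We include a proof for completeness.

\begin{lemma}\label{lem:lsc}
For every foliation by curves, $\eta:M\setminus S\to(0,+\infty]$ is lower semicontinuous.
\end{lemma}

\begin{proof}
Let~$f:\D\to M\setminus S$ be holomorphic and tangent to~$\F$, with~$f(0)=p$, and let~$r<1$. The graph of~$f$ is a closed Stein submanifold of~$\D\times(M\setminus S)$ and thus, by Siu's theorem~\cite{siu}, it has a Stein open neighborhood~$W$. Over~$M\setminus S$, $T_\F$ is a subbundle of~$TM$, and~$f'$ is a section, along the graph, of its pull-back to~$W$. By Cartan's Theorem~B, it extends to a holomorphic section~$V$ over~$W$.

The map~$f$ is a solution of the differential equation~$dx/dz=V(z,x)$, all of whose solutions are tangent to~$\F$. For~$q$ close to~$p$, the solution~$f_q$ such that~$f_q(0)=q$ is defined on~$\D_r$, and hence~$\eta(q)\geq r\|V(0,q)\|$. Thus, $\liminf_{q\to p}\eta(q)\geq r\|f'(0)\|$. We conclude by taking the supremum over~$r$ and~$f$.
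\end{proof}

To obtain upper semicontinuity, one takes uniformizations of the leaves through points~$p_n\to p$ and tries to pass to the limit. There are two obstacles. The sequence may fail to be normal, and its limit, if it exists, may run through~$S$ instead of staying in the leaf of~$p$. We will remove the second obstacle first, and then use this to remove the other one.

\section{Local results}

In this section, neither the compactness of~$M$ nor the hyperbolicity of~$\F$ is assumed.

\subsection{Limits of immersed disks}

Let~$Z$ be a holomorphic vector field. Along each of its non-constant orbits there is a holomorphic one-form without zeros, the \emph{time form}, which takes the value~$1$ on~$Z$. If~$f$ is a holomorphic immersion of a disk into such an orbit, then
\begin{equation}\label{eq:time}
Z\circ f=h\cdot f'
\end{equation}
for a holomorphic function~$h$ \emph{without zeros}, and the time form pulls back to~$dz/h$. The maximum principle applies both to~$h$ and to~$1/h$.

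\begin{prop}\label{prop:limit}
Let~$\F$ be a foliation by curves on~$M$, with singular set~$S$. Let~$\Sigma$ be a connected Riemann surface and let~$f_n:\Sigma\to M\setminus S$ be holomorphic immersions tangent to~$\F$ that converge, uniformly on compact sets, to~$f:\Sigma\to M$. Then one of the following holds:
\begin{itemize}
\item $f$ is constant;
\item $f(\Sigma)\subset S$;
\item $f(\Sigma)\cap S=\emptyset$, and~$f$ is an immersion into a leaf.
\end{itemize}
The same is true if the~$f_n$ are only defined on the members of an exhaustion of~$\Sigma$ by open sets.
\end{prop}

\begin{proof}
Suppose that~$f$ is not constant and that its image is not contained in~$S$. Then~$f^{-1}(S)$ and the set of critical points of~$f$ are discrete. Let~$z_0\in\Sigma$. Choose coordinates around~$f(z_0)$ and a vector field~$Z$ generating~$\F$ there, and denote by~$|\cdot|$ the Euclidean norm. Choose a closed coordinate disk~$B$ centered at~$z_0$ that is mapped by~$f$ into this chart, and such that neither~$Z\circ f$ nor~$f'$ vanishes on~$\partial B$.

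For large~$n$, let~$h_n$ be the function associated to~$f_n$ by~(\ref{eq:time}) in a neighborhood of~$B$. On~$\partial B$, the functions~$|h_n|=|Z\circ f_n|/|f_n'|$ converge uniformly to a positive continuous function. There is thus a constant~$C$ such that, for large~$n$, $C^{-1}\leq |h_n|\leq C$ on~$\partial B$. Since~$h_n$ has no zeros, both inequalities hold throughout~$B$. In the limit,
\begin{equation}\label{eq:compare}
C^{-1}|f'|\leq |Z\circ f|\leq C|f'| \quad\text{on } B.
\end{equation}

Let~$m\geq 1$ be the order of vanishing of~$f-f(z_0)$ at~$z_0$, so that~$f'$ vanishes there to order exactly~$m-1$. If~$f(z_0)$ were a zero of~$Z$, then~$Z\circ f$ would vanish at~$z_0$ to order at least~$m$, contradicting the first inequality in~(\ref{eq:compare}). Hence~$f(z_0)\notin S$ and, by the second inequality, $f'(z_0)\neq 0$. Finally, $f$ is tangent to~$\F$, since this condition is preserved by limits.
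\end{proof}

\begin{rmk}\label{rmk:cross}
A holomorphic curve tangent to~$\F$ may certainly cross~$S$: this is what a separatrix does. The proposition says that a disk parametrizing a separatrix, singular point included, is never a limit of disks immersed in leaves.
\end{rmk}

\begin{corollary}\label{cor:unif}
Let~$f_n:\D\to M\setminus S$ be uniformizations of leaves that converge, uniformly on compact sets, to~$f:\D\to M$, and let~$p=f(0)$.
\begin{itemize}
\item If~$p\in S$, then~$f(\D)\subset S$.
\item If~$p\notin S$, then the leaf through~$p$ is hyperbolic, $f$ is a uniformization of it, and~$\eta(f_n(0))\to\eta(p)$.
\end{itemize}
\end{corollary}

\begin{proof}
The first assertion follows directly from Proposition~\ref{prop:limit}. Suppose that~$p\notin S$. By~(\ref{eq:unif}) and Lemma~\ref{lem:lsc},
\[\|f'(0)\|=\lim_{n\to\infty}\eta(f_n(0))\geq\eta(p)>0.\]
In particular, $\eta(p)$ is finite and~$f$ is not constant. By Proposition~\ref{prop:limit}, $f$ takes values in the leaf through~$p$, and so~$\|f'(0)\|\leq\eta(p)$. Equality holds, and~$f$ is a uniformization.
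\end{proof}

\begin{exam}[Foliations on a ball]\label{ex:ball}
Let~$\F$ be a foliation by curves on a ball of~$\C^N$ or, more generally, on a taut manifold. Its leaves are hyperbolic, and every sequence of uniformizations such that~$f_n(0)$ converges has a convergent subsequence. Thus, $\eta$ is bounded near every point of the manifold and, by Corollary~\ref{cor:unif}, it is continuous away from~$S$ and tends to zero at each isolated point of~$S$. This gives the continuity obtained in~\cite{ln-cm} for special singularities, without any condition on them.
\end{exam}

\subsection{The Poincar\'e metric near an isolated singular point}

Let~$Z$ be a holomorphic vector field with an isolated zero at the origin of~$\C^N$. There exist~$\theta\geq 1$ and~$C>0$ such that, near the origin,
\begin{equation}\label{eq:loj}
|x|^\theta\leq C|Z(x)|.
\end{equation}
For instance, one may take for~$\theta$ the Milnor number~$\mu$ of~$Z$, since the ideal generated by the components of~$Z$ contains the $\mu$-th power of the maximal ideal. Replacing the maximum principle by Harnack's inequality in the previous argument gives the following estimate.

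\begin{thm}\label{thm:decay}
Let~$\F$ be a foliation by curves generated, in coordinates centered at an isolated singular point, by a vector field~$Z$ satisfying~(\ref{eq:loj}). Suppose that~$\eta$ is bounded in a punctured neighborhood of this point. Then, for every~$\epsilon>0$, there exists~$C_\epsilon$ such that, for~$x\neq 0$ close to the origin,
\[\eta(x)\leq C_\epsilon\,|Z(x)|^{\frac{1}{\theta}-\epsilon}.\]
\end{thm}

\begin{proof}
We may suppose that the metric is the Euclidean one in a neighborhood of the closed unit ball~$\overline{B}$, that~$Z$ is defined there, and that~(\ref{eq:loj}) holds and~$\eta$ is bounded on~$\overline{B}\setminus\{0\}$. There is some~$\tau>0$ such that the solution of~$Z$ issued from any point of~$\overline{B}$ is defined on~$\D_\tau$. Hence,
\begin{equation}\label{eq:lower}
\eta\geq\tau|Z|\quad\text{on }\overline{B}\setminus\{0\}.
\end{equation}

Let~$0<|x|\leq 1/2$ and let~$f$ be a uniformization such that~$f(0)=x$. By~(\ref{eq:unif}), $|f'|$ is bounded, independently of~$x$, at the points of~$\D_{1/2}$ that are mapped into~$\overline{B}$. There is thus some~$r>0$, independent of~$x$, such that~$f(\D_r)\subset B$. Let~$h$ be the function defined on~$\D_r$ by~(\ref{eq:time}), and let
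\[t=\tau|h(0)|=\frac{\tau|Z(x)|}{\eta(x)}.\]
By~(\ref{eq:unif}) and~(\ref{eq:lower}), $\tau|h|\leq 1$, so~$-\log(\tau|h|)$ is a non-negative harmonic function. Fix~$\rho\in(0,r)$ and let~$\kappa=(r-\rho)/(r+\rho)$. By Harnack's inequality, $\tau|h|\leq t^\kappa$ on~$\D_\rho$.

Let~$m_j$ be the supremum of~$|f|$ on the disk of radius~$2^{-j}\rho$. In what follows, $C_j$ denotes constants that do not depend on~$x$. On the disk of radius~$2^{-j-1}\rho$, Cauchy's estimates give~$|f'|\leq C_jm_j$, and thus, by~(\ref{eq:time}) and~(\ref{eq:loj}),
\[m_{j+1}^\theta\leq C_j\,t^\kappa m_j.\]
Since~$m_0\leq 1$, it follows by induction that~$m_j\leq C_jt^{a_j}$, for
\[a_j=\kappa\left(\theta^{-1}+\cdots+\theta^{-j}\right).\]
Using Cauchy's estimates once more, $\eta(x)=|f'(0)|\leq C_jt^{a_j}$. By the definition of~$t$, this reads
\[\eta(x)\leq C_j|Z(x)|^{a_j/(1+a_j)}.\]
As~$j\to\infty$, the exponent tends to~$\kappa/(\theta-1+\kappa)$, and the latter tends to~$1/\theta$ as~$\rho\to 0$.
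\end{proof}

\begin{exam}[Saddle-nodes]
Consider the foliation of the unit bidisk generated by~$Z=x^\theta\,\partial/\partial x+y\,\partial/\partial y$, for an integer~$\theta\geq 2$. Inequality~(\ref{eq:loj}) holds with this exponent. For small~$x\neq 0$, the leaf through~$(x,0)$ contains the disk of center~$x$ and radius~$|x|$ in the first axis, so that~$\eta(x,0)\geq|x|=|Z(x,0)|^{1/\theta}$. Thus, $1/\theta$ cannot be replaced by a larger number in Theorem~\ref{thm:decay}.
\end{exam}

\begin{rmk}
At a non-degenerate singular point, $\theta=1$. In this case, the more precise order of magnitude~$|x|\log(1/|x|)$ is known~\cite{dns, bacher}.
\end{rmk}

\section{Foliations on compact manifolds}

\subsection{The main theorem}

A holomorphic family of foliations on compact manifolds is a single foliation on the total space of the family, tangent to the fibers. We state our result in this form. The case of one foliation on a compact manifold is the one where the parameter space is a point.

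\begin{thm}\label{thm:main}
Let~$\pi:M\to T$ be a proper holomorphic map between complex manifolds, and let~$\F$ be a foliation by curves on~$M$, with singular set~$S$, whose leaves are contained in the fibers of~$\pi$. Let~$t_0\in T$ and~$M_0=\pi^{-1}(t_0)$. Suppose that all the leaves contained in~$M_0$ are hyperbolic, and that~$S\cap M_0$ contains no entire curve. Then there is an open neighborhood~$U$ of~$t_0$ such that, for~$M_U=\pi^{-1}(U)$:
\begin{enumerate}
\item $\eta$ is bounded on~$M_U\setminus S$; in particular, all the leaves in~$M_U$ are hyperbolic;
\item every sequence of uniformizations~$f_n$ such that~$f_n(0)$ converges in~$M_U$ has a subsequence that converges, uniformly on compact sets, either to the uniformization of a leaf or to a map with values in~$S$;
\item $\eta$ is continuous on~$M_U\setminus S$;
\item if~$S\cap M_0$ is finite, the extension of~$\eta$ by zero on~$S$ is continuous on~$M_U$.
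\end{enumerate}
\end{thm}

\begin{proof}
Suppose that the first assertion fails for every neighborhood of~$t_0$. There are then holomorphic immersions~$f_n:\D\to M\setminus S$, tangent to~$\F$, such that~$\|f_n'(0)\|\to\infty$, and whose images lie in fibers~$\pi^{-1}(t_n)$ with~$t_n\to t_0$. Since~$\pi$ is proper, these images are contained in a fixed compact set.

We reparametrize, following Brody~\cite{brody} and Zalcman~\cite{zalcman}. Let~$R_n$ be the maximum of~$(\frac{1}{2}-|z|)\|f_n'(z)\|$ on~$\{|z|\leq\frac12\}$, and let~$z_n$ be a point where it is attained. We have that~$R_n\to\infty$. The map
\[g_n(z)=f_n\left(z_n+\frac{z}{\|f_n'(z_n)\|}\right)\]
is an immersion of~$\D_{R_n}$ into a leaf, and
\[\|g_n'(0)\|=1,\qquad \|g_n'(z)\|\leq\frac{1}{1-|z|/R_n}.\]
By the Arzel\`a--Ascoli theorem, a subsequence converges to a holomorphic map~$g:\C\to M_0$ such that~$\|g'(0)\|=1$. This map is not constant and thus, by hypothesis, its image is not contained in~$S$. By Proposition~\ref{prop:limit}, it avoids~$S$ altogether, and takes values in a leaf. This leaf is contained in~$M_0$ and is not hyperbolic, a contradiction. This proves the first assertion.

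Let~$U$ be such that~$\eta\leq A$ on~$M_U\setminus S$, and let~$f_n$ be uniformizations such that~$f_n(0)\to p\in M_U$. Their images lie in a fixed compact set and, by~(\ref{eq:unif}), $\|f_n'(z)\|\leq A/(1-|z|^2)$ for large~$n$. A subsequence thus converges to a holomorphic map~$f$ with values in the fiber through~$p$. Corollary~\ref{cor:unif} gives the second assertion.

If~$p\notin S$, the same corollary shows that every sequence~$p_n\to p$ has a subsequence along which~$\eta(p_n)\to\eta(p)$. This is the third assertion.

Suppose finally that~$S\cap M_0$ is finite. It is contained in a finite union of disjoint coordinate balls. Since the restriction of~$\pi$ to~$S$ is proper, after shrinking~$U$ the same union contains~$S\cap\pi^{-1}(t)$ for every~$t\in U$. These sets are compact and analytic, and are therefore finite. If~$p\in S$, the above limit~$f$ takes values in one of them, and is constant. Hence~$\eta(f_n(0))=\|f_n'(0)\|$ tends to zero along the subsequence, and the last assertion follows.
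\end{proof}

\begin{rmk}\label{rmk:transversal}
The hypothesis on~$S$ was only used to rule out that the curve~$g$ lies in~$S$. Each vector~$g'(z)$ is a limit of vectors tangent to leaves, so it is enough to exclude the entire curves in~$S\cap M_0$ that have this property. In particular, the first three assertions hold if no non-zero vector tangent to~$S$ is a limit of vectors tangent to leaves. A transversality condition of this type was introduced by Gehlawat and Verma~\cite{gv} to study the beh avior of~$\eta$ at non-isolated singular points.
\end{rmk}

\subsection{Some consequences}

For a single foliation, we obtain the following characterization.

\begin{corollary}\label{cor:equiv}
For a foliation by curves with isolated singularities on a compact complex manifold~$M$, the following are equivalent:
\begin{itemize}
\item all the leaves are hyperbolic;
\item the foliation is Brody hyperbolic;
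\item $\eta$ extends to a continuous real-valued function on~$M$ that vanishes exactly on~$S$.
\end{itemize}
When they hold, the uniformizations of the leaves, together with the constant maps to the singular points, form a compact set. Moreover, there are positive constants~$C$ and~$\alpha$ such that~$\eta\leq C\,\mathrm{dist}(\cdot,S)^\alpha$ in a neighborhood of~$S$.
\end{corollary}

\begin{proof}
Each condition trivially implies the preceding one, and the first implies the last by Theorem~\ref{thm:main}. The compactness follows from the second part of that theorem, and the estimate from Theorem~\ref{thm:decay}.
\end{proof}

This applies, in particular, to every foliation on a compact complex surface whose singular set has codimension two, as is usually required.

\begin{corollary}\label{cor:open}
In a holomorphic family of foliations by curves on compact complex manifolds, the parameters for which the foliation is hyperbolic and has isolated singularities form an open set. Over this set, $\eta$ is jointly continuous in the point and the parameter.
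\end{corollary}

\begin{proof}
We apply Theorem~\ref{thm:main} to the total space of the family. That the singularities remain isolated was shown at the end of its proof.
\end{proof}

For instance, the hyperbolic foliations form an open subset of the space of foliations of degree~$d$ on~$\PP^N$ having isolated singularities. For~$d\geq 2$, this subset contains the foliations whose singularities are all non-degenerate~\cite{ln94}.

We also get some control on the topology of the leaves.

\begin{corollary}\label{cor:cycles}
In the setting of Theorem~\ref{thm:main}, suppose that~$S\cap M_0$ is finite. Let~$\gamma_n$ be closed geodesics of the Poincar\'e metrics of leaves, of bounded length, passing through points~$p_n\to p\in M_U$. If~$p\in S$, a subsequence of the~$\gamma_n$ converges uniformly to the point~$p$. Otherwise, a subsequence converges to a closed geodesic, of positive length, of the leaf through~$p$.
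\end{corollary}

\begin{proof}
Let~$f_n$ be a uniformization such that~$f_n(0)=p_n$, mapping the real diameter onto~$\gamma_n$. We have~$f_n\circ\sigma_n=f_n$, where~$\sigma_n\in\mathrm{Aut}(\D)$ is the translation along this diameter by the length of~$\gamma_n$. Passing to a subsequence, $f_n\to f$ and~$\sigma_n\to\sigma$, with~$f\circ\sigma=f$.

If~$p\in S$, then~$f$ is constant, which proves the first claim. Otherwise, $f$ is a uniformization. In this case, the~$f_n$ are injective on a fixed neighborhood of~$0$ for large~$n$. The points~$\sigma_n(0)$ stay outside of it, and~$\sigma$ is not the identity.
\end{proof}

\section{Examples}

\subsection{Degenerate singularities}

The first example shows that hyperbolicity is compatible with the presence of both degenerate singular points and tangent entire curves.

\begin{exam}[A pencil of quintics]
Let~$P=y^2z^3-x^5$, and let~$Q$ be a quintic form such that the curves~$\{P=0\}$ and~$\{Q=0\}$ of~$\PP^2$ meet transversely at~$25$ distinct points. Let~$\F$ be the foliation with isolated singularities having~$P/Q$ as a first integral. The base points are singular points of~$\F$ and, at each of them, the members of the pencil are smooth and pairwise transverse. By B\'ezout's theorem, an irreducible component of degree~$e$ of a member contains~$5e$ base points. Every leaf has thus at least five punctures, and~$\F$ is hyperbolic.

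At~$[0:0:1]$, the foliation is generated by a vector field whose linear part is~$y\,\partial/\partial x$. This singular point is degenerate, it is not a saddle-node, and its first non-zero jet has non-isolated zeros. Furthermore, the normalization of the rational curve~$\{P=0\}$ gives entire curves tangent to~$\F$. By Corollaries~\ref{cor:equiv} and~\ref{cor:open}, \emph{all} the foliations of the same degree that are close to~$\F$ are Brody hyperbolic and have continuous Poincar\'e metrics. This includes those that keep the nilpotent singularity or the invariant rational curve.
\end{exam}

\subsection{Non-isolated singularities}

We now show that the hypothesis on~$S$ in Theorem~\ref{thm:main} cannot be removed. The mechanism is that of Brunella's \emph{vanishing ends}~\cite{brunella-cime}: a small birational modification punctures some leaves without affecting most of their neighbors.

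We will use the following theorem of Lins Neto~\cite{ln00}: \emph{if a foliation by curves on a compact complex manifold has only non-degenerate singularities, and its tangent line bundle has a metric of negative curvature, then it is hyperbolic and its Poincar\'e metric is continuous}.

\begin{exam}[A discontinuous Poincar\'e metric]\label{ex:flop}
Let~$X_0$ and~$X$ be the two projective small resolutions of the quadric cone~$\{x_1x_2=x_3x_4\}\subset\PP^4$, and let~$\Gamma\subset X_0$ and~$R\subset X$ be their exceptional curves. These are smooth rational curves with normal bundle~$\mathcal{O}(-1)^{\oplus2}$, and~$X_0\setminus\Gamma=X\setminus R$. A line bundle~$A_0$ on~$X_0$ determines a line bundle~$A$ on~$X$ that agrees with it on this open set, and~$A\cdot R=-A_0\cdot\Gamma$.

Choose~$A_0$ ample, such that~$TX_0\otimes A_0$ is generated by its global sections and such that~$j=A_0\cdot\Gamma$ is at least~$3$. A general section~$v$ of~$TX_0\otimes A_0$ has only non-degenerate zeros, none of them on~$\Gamma$. By Lins Neto's theorem, the foliation~$\F_0$ that it defines is hyperbolic and has a continuous Poincar\'e metric. In particular, $\Gamma$ is not a leaf, and it meets each leaf in a discrete subset of that leaf.

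By Hartogs' theorem, $v$ extends to a section of~$TX\otimes A$, and defines a foliation~$\F$ on~$X$. Since
\[(TX\otimes A)|_R\simeq\mathcal{O}(2-j)\oplus\mathcal{O}(-1-j)^{\oplus 2}\]
has no non-zero sections, the singular set of~$\F$ is the union of~$R$ and a finite set. The leaves of~$\F$ are the Riemann surfaces~$L\setminus\Gamma$, where~$L$ is a leaf of~$\F_0$. They are all hyperbolic.

Let~$L$ be a leaf of~$\F_0$ that meets~$\Gamma$, and let~$p\in L\setminus\Gamma$. The union of the leaves meeting~$\Gamma$ is a countable union of holomorphic images of two-dimensional manifolds, and has measure zero. There are thus points~$p_n\to p$ whose leaves do not meet~$\Gamma$. At these points the Poincar\'e metrics of~$\F$ and~$\F_0$ coincide, and they converge to the Poincar\'e metric of~$L$ at~$p$. But the latter is strictly smaller than that of~$L\setminus\Gamma$. Hence, \emph{the Poincar\'e metric of the hyperbolic foliation~$\F$ is not continuous at~$p$}.

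By Corollary~\ref{cor:unif}, the uniformizations of the leaves of~$\F$ do not form a normal family, and~$\F$ is not Brody hyperbolic either.
\end{exam}

\end{document}
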